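\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Sharp large deviation asymptotics for the Airy point process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute large deviation probabilities of the Airy$_\beta$ point process, for every $\beta>0$, up to a polylogarithmic error in the exponent. The logarithm of the probability of finding prescribed numbers of points beyond $r$ prescribed levels is given by Dyson's free energy, an electrostatic term plus an entropy term, with error at most $C_\beta r\log^6L$. Here $L$ bounds the levels, the counts and the inverse spacings of the levels. The estimate is non-asymptotic, needs no non-degeneracy of the equilibrium measure, and extends to piecewise analytic external potentials.

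In particular, we identify the term of order $k$ that follows the speed $k^2$ term of the large deviation principle, and the sharp constant in the moderate deviations of the counting function.
\end{abstract}

\section{Introduction}

The Airy point process \cite{TW} is the determinantal point process that describes the largest eigenvalues of the Gaussian unitary ensemble. It is the case $\beta=2$ of the Airy$_\beta$ process, whose points are the negatives of the eigenvalues $\lambda_1<\lambda_2<\cdots$ of the stochastic Airy operator \cite{RRV}. We fix $\beta>0$ and write
\[
N(x):=\#\{i:\lambda_i\le x\},\qquad \mu_k:=\frac1k\sum_{i\ge1}\delta_{k^{-2/3}\lambda_i}.
\]
For large $k$, the measure $\mu_k$ is typically close to the measure $\nu_0$ with density $\rho_0(x):=\pi^{-1}\sqrt{x_+}$ and distribution function $h_0(x):=\frac2{3\pi}x_+^{3/2}$.

The deviations of $\mu_k$ from $\nu_0$ govern the lower tail of the KPZ equation, and a large deviation principle (LDP) with speed $k^2$ was conjectured for this reason in \cite{CG,CGKLT}. The KPZ tail itself was found in \cite{Tsa,CC}. Zhong \cite[Theorem 1.1]{Z1} proved non-matching upper and lower bounds for the restriction of $\mu_k$ to a bounded window, and in \cite{Z2} obtained the full LDP on a window for integer $\beta$. Quastel and Rodriguez \cite{QR} built on this to treat the Airy line ensemble. These principles determine log-probabilities up to $o(k^2)$.

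A much finer prediction goes back to Dyson \cite{Dys}: the electrostatic energy should be corrected by $1-\beta/2$ times an entropy. It has been applied to eigenvalue counts in \cite{FS,FW}. For the probability of one large gap, the prediction and further terms are known; see \cite{BBD,DIK} for the Airy point process, \cite{VV} for the bulk, and \cite{BEMN,Tail,Gap} for the conjecture and recent proofs at the edge with general $\beta$. The paper \cite{Gap} also allows a fixed number of points in the gap. For a gas of finitely many particles on the macroscopic scale, the entropy term appears in \cite{BG,LS}, under regularity assumptions on the equilibrium measure. In this article we prove Dyson's formula for general deviations of the Airy$_\beta$ process, uniformly over all scales.

We first define the two terms of the formula. We write $\mu(f)$ for $\int f\,d\mu$.

\begin{definition}
Let $\mathcal M$ be the set of positive Borel measures on $\R$ that are finite on every $(-\infty,x]$. Convergence in $\mathcal M$ is convergence of distribution functions at the continuity points of the limit. For $\mu\in\mathcal M$, let $h_\mu(x):=\mu((-\infty,x])-h_0(x)$, let $\zeta(x):=\frac43x_-^{3/2}$, and set
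\[
I(\mu):=\cE(h_\mu)+\mu(\zeta),\qquad \cE(h):=\iint_{x<y}\Big(\frac{h(y)-h(x)}{y-x}\Big)^2dx\,dy .
\]
If $\mu$ has density $\rho$, we set $S(\mu):=\int(\rho\log\rho-\rho_0\log\rho_0)\,dx$ whenever the integral converges absolutely.
\end{definition}

\begin{definition}\label{D:prob}
Let $L\ge2$. A \emph{deviation problem of size $L$} consists of:
\begin{itemize}
\item levels $a_1<\dots<a_r$ in $[-L,L]$, with $r\ge1$ and $a_{j+1}-a_j\ge1/L$;
\item a possibly empty set $\mathcal J\subseteq\{1,\dots,r\}$, and integers $m_j\in[0,L]$ for $j\in\mathcal J$, non-decreasing in $j$;
\item a function $f:\R\to[-L,L]$ that is constant on $(-\infty,a_1)$ and zero on $(a_r,\infty)$. Its restriction to each $(a_j,a_{j+1})$ must extend holomorphically to the open disc with this diameter, with $|f'|,|f''|\le L$ there. Jumps at the $a_j$ are allowed.
\end{itemize}
Its \emph{equilibrium measure} $\mu_*$ is the minimizer of $I(\mu)+\mu(f)$ among the $\mu\in\mathcal M$ with $\mu((-\infty,a_j])=m_j$ for all $j\in\mathcal J$.
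\end{definition}

We will see that $\mu_*$ exists and is unique, and that $S(\mu_*)$ is defined. Our main result is the following.

\begin{theorem}\label{Main1}
For every $\beta>0$ there is a constant $C$, depending only on $\beta$, such that every deviation problem of size $L$ satisfies
\begin{multline}\label{eq:main}
\Big|\log\E\Big[e^{-\frac\beta2\sum_if(\lambda_i)}\,\one\{N(a_j)=m_j\text{ for all }j\in\mathcal J\}\Big]\\
+\frac\beta2\big(I(\mu_*)+\mu_*(f)\big)+\Big(1-\frac\beta2\Big)S(\mu_*)\Big|\le Cr\log^8L .
\end{multline}
If $f$ is a step function, in particular if $f=0$, the bound improves to $Cr\log^6L$.
\end{theorem}

\begin{remark}\label{R:scale}
Dilate a measure by $k^{2/3}$ and multiply its mass by $k$. This preserves $\nu_0$ and multiplies $I$ by $k^2$. It multiplies $S(\mu_*)$ by $k$, because $\mu_*-\nu_0$ turns out to have total mass zero. Thus, for fixed levels and uniformly over non-decreasing counts $m_j=O(k)$,
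\begin{multline*}
\log\PP\big(N(k^{2/3}a_j)=m_j,\ 1\le j\le r\big)\\
=-\frac\beta2k^2I(\mu)-\Big(1-\frac\beta2\Big)kS(\mu)+O(\log^6k),
\end{multline*}
where $\mu$ minimizes $I$ subject to $\mu((-\infty,a_j])=m_j/k$. Its density has the form $\pi^{-1}(x+\sum_jp_j/(a_j-x))_+^{1/2}$. For the Airy point process the entropy term vanishes, so the error $o(k^2)$ of the LDP becomes $O(\log^6k)$. The estimate remains valid where components of $\supp\mu$ appear or merge.
\end{remark}

\begin{remark}
For the event $N(t)=0$ with $t>0$, the measure $\mu_*$ has density $(x-t/2)/(\pi\sqrt{x-t})$ on $(t,\infty)$. Then $I(\mu_*)=t^3/12$ and $S(\mu_*)=\frac{\sqrt2}3t^{3/2}$, in agreement with \cite{BEMN}. For $\beta=2$ the next term is $-\frac18\log t$ \cite{BBD,DIK}, so the right side of \eqref{eq:main} cannot be replaced by $o(\log L)$. The theorem is therefore sharp, for fixed $r$, up to the power of the logarithm. We do not know whether $Cr\log L$ is a valid bound.
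\end{remark}

Theorem \ref{Main1} contains the LDP, and it gives the second-order term for non-analytic test functions as well. If $f$ is bounded, piecewise continuous and zero near $+\infty$, we let $\mu^f$ be the minimizer of $I(\mu)+\mu(f)$ over $\mathcal M$, and $J(f)$ the minimum.

\begin{theorem}\label{Main2}
Let $k\to\infty$.
\begin{enumerate}
\item[(a)] (First order) The measures $\mu_k$ satisfy the LDP in $\mathcal M$ with speed $k^2$ and good rate function $\frac\beta2I$.
\item[(b)] (Second order) Let $f$ be constant near $-\infty$, zero near $+\infty$, and of class $C^{1,\alpha}$ for some $\alpha\in(0,1]$. Then
\[
\log\E\, e^{-\frac\beta2k^2\mu_k(f)}=-\frac\beta2k^2J(f)-\Big(1-\frac\beta2\Big)kS(\mu^f)+o(k).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) is recorded to connect Theorem \ref{Main1} with \cite{Z1,Z2}. Restriction to a window is continuous at atomless measures, and hence wherever $I<\infty$. So (a) gives an LDP on each window. For integer $\beta$, this is the theorem of \cite{Z2}, and the two rate functions agree by uniqueness.
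\end{remark}

Because Theorem \ref{Main1} is uniform, it also covers moderate deviations.

\begin{theorem}\label{Main3}
Let $\lambda\to\infty$ and $k:=\lambda^{3/2}$. Let $m$ be an integer such that $\Delta:=m-\frac2{3\pi}k$ satisfies $\log^4k\le|\Delta|=o(k)$. Then
\[
\log\PP(N(\lambda)=m)=-(1+o(1))\frac{\beta\pi^2\Delta^2}{2\log(k/|\Delta|)}.
\]
\end{theorem}

\begin{remark}
The corresponding tail bound in \cite[Proposition 3.2]{Z1} is $\exp(Ck\log k-c\Delta^2/\log(2k/|\Delta|))$. It has an unspecified constant $c$ and is trivial for $|\Delta|\le\sqrt k$.
\end{remark}

We prove Theorem \ref{Main1} for the Gaussian $\beta$-ensemble, with bounds that are uniform in the number of particles. Convergence in distribution then suffices to reach the Airy$_\beta$ process. There are three steps.

\paragraph{Step 1} \textbf{The equilibrium measure.} As in the classical theory \cite{DKM}, its Stieltjes transform solves a quadratic equation. We deduce that almost all of its mass lies in a few intervals on each of which the density varies by a bounded factor.

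\paragraph{Step 2} \textbf{Rigidity of the tilted gas.} Moving one particle gives a lower bound for the derivative of the characteristic polynomial at each of its zeros. The maximum principle turns this into a $\log^2$ bound on the discrepancy. Neither convexity nor a prior local law is needed, and the potential may jump. The one-particle identity is of the kind used by Ameur \cite{Ame} for planar ensembles. The passage to discrepancy follows an idea of Blatt \cite{Bla}, and maximum principles for Coulomb gases appear in \cite{Tho}.

\paragraph{Step 3} \textbf{Comparison of partition functions.} We split off the mean-field energy as in \cite{SS}. Then we map rigid configurations of the untilted gas to the tilted one, and conversely. On the intervals from Step 1 we use monotone transport, as in \cite{Shc,BFG}, and its Jacobian produces the entropy. The few remaining particles are placed by hand, which also lets us match the counts exactly.

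\bigskip
The proof also describes the process on the rare event.

\begin{theorem}\label{Main4}
Reweight the law of $(\lambda_i)$ by the random variable inside the expectation in \eqref{eq:main}, and normalize. Under the new law, with probability at least $1-1/L$,
\[
|N(x)-\mu_*((-\infty,x])|\le C\big(r\log^8L+\log(1+|x|)\big)^2\qquad\text{for all }x\in\R .
\]
\end{theorem}

Throughout, $\jb w:=(1+|w|^2)^{1/2}$, $\mathbb H$ is the upper half-plane, and $V_\xi(x):=-2\int\log|x-y|\,d\xi(y)$. Unless stated otherwise, $C$ and $c$ are positive constants that depend only on $\beta$ and may change at each occurrence, also in expressions such as $L^C$. A problem of size $L$ also has every larger size, so we may assume that $L$ is large.

Section \ref{S2} collects background. Sections \ref{S3}, \ref{S4} and \ref{S5} carry out the three steps, and Section \ref{S6} contains the proofs of the theorems.

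\section{Stochastic Airy operator, Gaussian $\beta$-ensemble, and logarithmic energy}\label{S2}

\subsection{Stochastic Airy operator and Gaussian $\beta$-ensemble}

The stochastic Airy operator is $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'(x)$ on the half-line, with a Dirichlet condition, where $B'$ is white noise. Almost surely its eigenvalues tend to $+\infty$ \cite{RRV}. In the edge variables $x=n^{1/6}(2\sqrt n-\lambda)$, the Gaussian $\beta$-ensemble is the law of $x_1<\dots<x_n$ with density proportional to
\begin{equation}\label{eq:GbE}
\prod_{i<j}|x_i-x_j|^\beta\, e^{-\frac\beta2\sum_iQ_n(x_i)},\qquad Q_n(x):=-2n^{1/3}x+\tfrac12n^{-1/3}x^2 .
\end{equation}

\begin{proposition}[{\cite[Theorem 1.1]{RRV}}]\label{P:RRV}
For each fixed $l$, the vector $(x_1,\dots,x_l)$ converges in distribution to $(\lambda_1,\dots,\lambda_l)$ as $n\to\infty$.
\end{proposition}

Let $\mathrm{sc}_n$ be the semicircle measure of mass $n$, with density $\pi^{-1}(x-\frac14n^{-2/3}x^2)_+^{1/2}$. It is classical that $Q_n+V_{\mathrm{sc}_n}$ is a constant plus a function $\zeta_n\ge0$ which vanishes on $[0,4n^{2/3}]$ and satisfies $\zeta_n(-x)=2\int_0^x(t+\frac14n^{-2/3}t^2)^{1/2}dt$ for $x>0$. Hence $\zeta_n\ge\zeta$, and $\zeta_n\to\zeta$ locally in $C^1$.

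\subsection{Logarithmic energy}

The quadratic form $\cE$ is M\"obius invariant. The Cayley transform therefore identifies the functions of finite energy with the space $H^{1/2}(\mathbb T)$ on the circle, and $W^{1,3/2}(\mathbb T)\subset H^{1/2}(\mathbb T)\subset L^3(\mathbb T)$. We denote the associated bilinear form by $\cE(\cdot,\cdot)$. For $\cE(h)<\infty$ and $w\in\mathbb H$, put $G_h(w):=\int h(x)(x-w)^{-2}dx$. Parseval's identity on $\mathbb T$ gives the standard formulas
\begin{equation}\label{eq:pars}
\cE(h)=\frac1\pi\int_{\mathbb H}|G_h|^2,\qquad \cE(h,g)=-\int h(x)\tilde g'(x)\,dx .
\end{equation}
Here $\tilde g(x):=\mathrm{p.v.}\int\frac{g(y)}{y-x}dy$, and we use the second formula for $g,\tilde g\in W^{1,3/2}(\mathbb T)$ with $g(\infty)=0$. Since $\int(x-w)^{-2}dx=0$ and $|\frac1{x-w}-\frac1{y-w}|\le\frac1{\im w}$, we also have
\begin{equation}\label{eq:Gsq}
G_h(w)^2=-\iint_{x<y}\frac{(h(y)-h(x))^2}{(x-w)^2(y-w)^2}\,dx\,dy,\qquad |G_h(w)|\le\frac{\cE(h)^{1/2}}{\im w}.
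\end{equation}

Now let $\sigma$ be a signed measure of total mass zero that consists of finitely many distinct unit atoms and of a density in $L^{3/2}$ which is $O(|x|^{-3/2})$ at infinity. Let $d(x):=\sigma((-\infty,x])$. If $A$ is a finite union of intervals that contains $n_A$ atoms, none of them on its boundary, we define
\[
W_A(\sigma):=\lim_{\epsilon\to0}\Big[\iint_{x,y\in A,\ y-x>\epsilon}\Big(\frac{d(y)-d(x)}{y-x}\Big)^2dx\,dy-n_A(1-\log\epsilon)\Big].
\]

\begin{lemma}\label{L:W}
We have $W_\R(\sigma)=-\iint_{x\ne y}\log|x-y|\,d\sigma(x)d\sigma(y)$. In particular, if there are no atoms, then $\cE(d)$ is the logarithmic energy of $\sigma$.
\end{lemma}

\begin{proof}
As $\sigma(\R)=0$,
\[
\int(d(x+t)-d(x))^2dx=\iint(t-|u-v|)_+\,d\sigma d\sigma=-\iint\min\{t,|u-v|\}\,d\sigma d\sigma .
\]
Integrate against $t^{-2}dt$ over $(\epsilon,\infty)$, and subtract the constant $1-\log\epsilon$ from the kernel. This gives $-\iint k_\epsilon(|u-v|)\,d\sigma d\sigma$, where $k_\epsilon(t)=\log t$ for $t\ge\epsilon$ and $k_\epsilon(t)=\log\epsilon-1+t/\epsilon$ for $t<\epsilon$. Each atom contributes $1-\log\epsilon$ on the diagonal. Off the diagonal, dominated convergence applies.
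\end{proof}

\begin{lemma}\label{L:I}
The function $I$ is strictly convex where it is finite. Its sublevel sets are compact and consist of atomless measures. For $Y\ge1$,
\begin{equation}\label{eq:mass}
\mu((-\infty,Y])\le CY^{3/2}+4Y\,I(\mu)^{1/2}+Y^{-3/2}I(\mu).
\end{equation}
\end{lemma}

\begin{proof}
If $\cE(h_\mu-h_{\mu'})=0$, then $h_\mu-h_{\mu'}$ is constant, and it vanishes at $-\infty$. This gives strict convexity. A jump of $h_\mu$ makes $\cE(h_\mu)$ infinite. By the Cauchy--Schwarz inequality, the averages of $h_\mu$ over $[Y,Y+1]$ and $[-Y-1,-Y]$ differ by at most $4Y\cE(h_\mu)^{1/2}$. Moreover, $\mu((-\infty,-Y])\le Y^{-3/2}\mu(\zeta)$. These two bounds give \eqref{eq:mass} and, with Helly's theorem, the relative compactness of the sublevel sets. These sets are closed by Fatou's lemma.
\end{proof}

Let $f$ be bounded, piecewise continuous and zero near $+\infty$. Taking $Y$ large in \eqref{eq:mass} shows that an upper bound on $I(\mu)+\mu(f)$ implies one on $I(\mu)$. On a sublevel set of $I$, both $\mu(f)$ and $\mu((-\infty,a_j])$ are continuous in $\mu$. So $\mu^f$ exists and is unique. The same holds for $\mu_*$ once the constraints are met by some measure with $I<\infty$. By compactness and uniqueness, $\mu^f$ is continuous under uniform convergence of functions $f$ that vanish on a common half-line.

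\section{Estimates for the equilibrium measure}\label{S3}

In this section we fix a deviation problem of size $L$. We do not use here that the $m_j$ are integers. Put $\delta(x):=\min_j|x-a_j|$ and $Y:=2+\max_j|a_j|$. The \emph{cells} are the components of $\R\setminus\{a_j:j\in\mathcal J\}$. We write
\[
h:=h_{\mu_*},\qquad s(w):=i\sqrt w+G_h(w),\qquad s_1(w):=s(w)-\int_{-Y}^Y\frac{d\mu_*(y)}{y-w}.
\]

\begin{proposition}\label{P:eq}
The measure $\mu_*$ exists, and there is $R=L^C\ge L^4$ such that the following hold.
\begin{enumerate}
\item[(a)] There are real numbers $p_j$ such that, for $w\in\mathbb H$,
\begin{equation}\label{eq:quad}
s(w)^2+w+\int\frac{f'(y)}{y-w}\,d\mu_*(y)+\sum_{j=1}^r\frac{p_j}{a_j-w}=0 .
\end{equation}
\item[(b)] The measure $\mu_*$ has density $\rho_*=\pi^{-1}\sqrt{q_+}$, where
\begin{equation}\label{eq:q}
q(x)=x-\frac{f'(x)^2}4-f'(x)s_1(x)+\int_{-Y}^Y\frac{f'(y)-f'(x)}{y-x}\,d\mu_*(y)+\sum_{j=1}^r\frac{p_j}{a_j-x},
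\end{equation}
and $f's_1$ is read as $0$ outside $[a_1,a_r]$. If $\delta(x)>0$, then $q$ extends holomorphically to $\{|z-x|\le\delta(x)/2\}$, where it is bounded by $R(\jb x+\delta(x)^{-1})$. For all $x$, $\|\rho_*\|_{L^{3/2}[x-1,x+1]}\le\frac12R\jb x^{1/2}$.
\item[(c)] We have $\rho_*=0$ on $(-\infty,-R]$, and $|h|+x|h'|+x^2|h''|\le Rx^{-1/2}$ for $x\ge R$. In particular $\mu_*-\nu_0$ has mass zero, and $S(\mu_*)$ is defined.
\item[(d)] Let $V:=V_{\mu_*-\nu_0}$. There is a function $\ell$, constant on each cell and zero on the last one, such that $U_1:=V+\zeta+f-\ell$ is non-negative and vanishes on $\supp\mu_*$, except possibly at the $a_j$. Moreover, $|V|+|f|+|\ell|\le R/2$ and $|V(x)-V(y)|\le R|x-y|^{1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the distribution function that is $0$ to the left of $-2L$, equals $h_0$ to the right of $4L$, and interpolates linearly through the points $(a_j,m_j)$ in between. It meets the constraints and has $I\le L^C$. Hence $\mu_*$ exists. Using \eqref{eq:mass} with $2L$ in place of $Y$, we get $I(\mu_*)\le L^C$, and then $\mu_*((-\infty,Y])\le L^C$. Integration by parts shows that $\im s(w)=\int\im\frac1{y-w}\,d\mu_*(y)$. Consequently $s_1$ extends holomorphically across $(-Y,Y)$ and is real there. By \eqref{eq:Gsq}, $|s(i)|\le L^C$, so $|s_1|\le L^C$ on $\{|w|\le Y-1\}$.

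(a) Let $\psi$ be a real linear combination of real and imaginary parts of functions $(x-w)^{-1}$ with $w\in\mathbb H$. Let $\phi_t(x):=x+t\psi(x)$, and let $\mu^{(t)}$ be the image of $\mu_*$ under $\phi_t$. With $g_t:=h+h_0-h_0\circ\phi_t$, a change of variables gives
\[
\cE(h_{\mu^{(t)}})=\iint_{x<y}(g_t(y)-g_t(x))^2\frac{\phi_t'(x)\phi_t'(y)}{(\phi_t(y)-\phi_t(x))^2}\,dx\,dy .
\]
The map $t\mapsto\psi\cdot(\rho_0\circ\phi_t)$ is continuous in $W^{1,3/2}(\mathbb T)$, so $g_t=h-t\rho_0\psi+o(t)$ in $H^{1/2}(\mathbb T)$. The kernel equals $(y-x)^{-2}(1+t\Psi+O(t^2))$ uniformly, where
\[
\Psi(x,y):=\psi'(x)+\psi'(y)-2\,\frac{\psi(y)-\psi(x)}{y-x}.
\]
Thus the derivative of $I(\mu^{(t)})$ at $t=0$ is a linear functional $\mathcal L(\psi)$, which we extend complex-linearly.

For $\psi=(x-w)^{-1}$ we have $\Psi=-(\psi(x)-\psi(y))^2$. So \eqref{eq:Gsq} gives
\[
\mathcal L(\psi)=G_h(w)^2-2\cE(h,\rho_0\psi)-2\int\sqrt{x_-}\,\psi\,d\mu_* .
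\]
For $g=\rho_0\psi$ one has $\tilde g(x)=-(\sqrt{x_-}+i\sqrt w)/(x-w)$. By \eqref{eq:pars} and integration by parts, $\cE(h,\rho_0\psi)=-\int\sqrt{x_-}\,\psi\,d\mu_*-i\sqrt w\,G_h(w)$. Hence $\mathcal L(\psi)=s(w)^2+w$.

If $\psi$ vanishes at every $a_j$, then $\mu^{(t)}$ meets the constraints for small $|t|$, and so $\mathcal L(\psi)+\mu_*(f'\psi)=0$. The functional $\psi\mapsto\mathcal L(\psi)+\mu_*(f'\psi)$ is therefore a real linear combination of the values $\psi(a_j)$. This is \eqref{eq:quad}.

We also need a bound on $p_j$. On the circle $|w-a_j|=\varrho:=1/(2L)$, the last sum in \eqref{eq:quad} is at most $L^C|\im w|^{-2}$ in modulus, by \eqref{eq:quad}, \eqref{eq:Gsq} and reflection. Multiply it by $(1-(w-a_j)^2/\varrho^2)^2$, which has modulus $4|\im w|^2/\varrho^2$ there, and integrate over the circle. This gives $|p_j|\le L^C$. Note also that $r\le3L^2$.

(b) For $w=x+iv$ with $\delta(x)>0$ and $0<v\le1$, rewrite \eqref{eq:quad} as
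\begin{multline*}
-\Big(s(w)+\frac{f'(x)}2\Big)^2=w-\frac{f'(x)^2}4-f'(x)s_1(w)\\
+\int_{-Y}^Y\frac{f'(y)-f'(x)}{y-w}\,d\mu_*(y)+\sum_j\frac{p_j}{a_j-w}.
\end{multline*}
The integrand is at most $L$ if no $a_j$ lies between $x$ and $y$, and at most $2L/\delta(x)$ otherwise. So $s$ is locally bounded up to the real axis away from the $a_j$. As $\mu_*$ has no atoms, it is absolutely continuous. Letting $v\to0$ gives $\pi\rho_*=\sqrt{q_+}$. The same bounds on the integrand give the holomorphic extension. The $L^{3/2}$ bound follows from $\rho_*\le L^C(\jb x^{1/2}+\delta^{-1/2})$.

(c) By \eqref{eq:quad} and $\im s>0$, we have $s(w)=i\sqrt w\,(1+\tau(w))$ for $|w|\ge L^C$. Here $\tau$ is holomorphic in this neighbourhood of $\infty$, real on the real axis, and bounded by $L^C|w|^{-2}$. This gives the vanishing of $\rho_*$ far to the left, and the bounds on $h'$ and $h''$. Hence $\mu_*-\nu_0$ is a finite signed measure with Stieltjes transform $G_h=O(|w|^{-3/2})$. So its mass is zero, and the bound on $h$ follows.

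(d) The density of $\mu_*-\nu_0$ has $L^{3/2}$ norm at most $L^C$, and
\begin{equation}\label{eq:hol}
\big\|\log|w-\cdot|-\log|w'-\cdot|\big\|_{L^3(\R)}\le C|w-w'|^{1/3},\qquad w,w'\in\mathbb C .
\end{equation}
With (c), this gives the bounds on $V$, and $V(x)\to0$ as $x\to\infty$. Let $A,A'$ be bounded intervals in one cell, with $\mu_*(A)>0$. Perturb $\mu_*$ in the direction $\one_{A'}dx/|A'|-\mu_*|_A/\mu_*(A)$. By Lemma \ref{L:W} and minimality, the $\mu_*$-average of $V+\zeta+f$ over $A$ is at most its Lebesgue average over $A'$. So we may take $\ell$ on each cell to be the essential infimum of $V+\zeta+f$ on that cell. On the last cell it is zero, as one sees by letting $x\to\infty$.

Finally, we choose $R=L^C$ larger than all the bounds above.
\end{proof}

It is convenient to truncate the tail of $h$. Let $\chi$ be a fixed smooth cutoff, dilated so that $\chi=1$ on $(-\infty,X]$ and $\chi=0$ on $[2X,\infty)$, where $X\ge R+1$. Let $\nu_1$ have density $\rho_1:=\rho_0+(\chi h)'$. By Proposition \ref{P:eq}(c), $\rho_0/2\le\rho_1\le2\rho_0$ on $[R,\infty)$.

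The measure $\nu_1-\mu_*$ has mass zero and is supported in $[X,\infty)$, where $V=0$. Its density $g$ satisfies $|g|+|xg'|\le CRx^{-3/2}$. Hence its potential $e_X:=V_{\nu_1-\mu_*}$ satisfies $|e_X|\le CRX^{-1/2}$ and $|e_X'(x)|\le CR(X+|x|)^{-3/2}$. We now fix $X=L^C$ so large that $|h|\le1$ on $[X,\infty)$ and
\begin{equation}\label{eq:cut}
|I(\nu_1)-I(\mu_*)|\le1,\qquad|S(\nu_1)-S(\mu_*)|\le1,\qquad\|e_X\|_*\le\tfrac12,
\end{equation}
where $\|e\|_*:=\sup|e|+\int\log^2(L\jb x)\,|de(x)|$. Put $\Lambda:=[-3X,3X]$.

An open interval is \emph{regular} for a density $\rho$ if, on this interval, $\rho$ is $C^1$, $L^{-C}\le\rho\le L^C$, $|\rho'|\le L^C$, and $\int|\rho'|/\rho\le1$. We set $\Theta:=r\log L$ if $f$ is a step function, and $\Theta:=r\log^3L$ otherwise.

\begin{proposition}\label{P:reg}
For $\iota\in\{0,1\}$, there are at most $C\Theta$ disjoint intervals in $\Lambda$ that are regular for $\rho_\iota$ and whose union $\mathcal R_\iota$ satisfies $\nu_\iota(\Lambda\setminus\mathcal R_\iota)\le1$.
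\end{proposition}

\begin{proof}
We have $|\rho_\iota'|/\rho_\iota\le C/x$ on $[1,3X]$ if $\iota=0$, and on $[R,3X]$ if $\iota=1$. So $C\log L$ intervals suffice there. It remains to treat $\rho_*$ on $(-R,R)$.

Choose $\theta=L^{-C}$ so small that $\{|x|<R:\ \delta\le\theta\text{ or }q\le3\theta\}$ has $\mu_*$-mass at most $1$. Let $\mathcal O:=\{|x|<R:\ \delta>\theta,\ q>\theta\}$, and let
\[
v:=\int_{\mathcal O}\frac{|q'|}q=\int_\theta^{L^C}\#\{x\in\mathcal O:q(x)=t\}\,\frac{dt}t .
\]
Keep the components of $\mathcal O$ on which $q$ exceeds $3\theta$ somewhere. All but at most $r+1$ of them have an endpoint where $q=\theta$, and each such component contributes at least $1$ to $v$. Cutting the components into pieces with $\int|q'|/q\le1$ yields at most $C(v+r)$ regular intervals. So it suffices to show that $v\le C\Theta$.

If $f$ is a step function, then $q=t$ has at most $r+1$ solutions, and $v\le Cr\log L$. In general, cover $\mathcal O$ by $Cr\log L$ intervals $\{|x-x_0|\le\delta(x_0)/4\}$ with $\delta(x_0)\ge\theta$ and $|x_0|\le R$. By Proposition \ref{P:eq}(b) and Jensen's formula, each of them contains at most $C\log(L^C/|q(x_0)-t|)$ solutions of $q=t$. Each therefore contributes at most $C\log^2L$ to $v$.
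\end{proof}

\section{Rigidity for tilted $\beta$-ensembles}\label{S4}

The following proposition concerns a general log-gas. Its constants do not depend on the number of particles.

\begin{proposition}\label{P:rig}
Let $R$ be sufficiently large, depending on $\beta$. Let $\xi$ be a compactly supported positive measure of mass $n$ with density $\rho$. Let $(x_1,\dots,x_n)$ have a probability density $p$ proportional to $\prod_{i<j}|x_i-x_j|^\beta\exp(-\frac\beta2\sum_i(U-V_\xi)(x_i))$. Assume that:
\begin{enumerate}
\item[(i)] $\|\rho\|_{L^{3/2}[x-1,x+1]}\le R\jb x^{1/2}$ for all $x$, $\rho=0$ on $(-\infty,-R]$, and $\rho\ge\sqrt R/10$ on $[R,R+1]$;
\item[(ii)] $U\ge\max\{-1,\zeta-R\}$ almost everywhere;
\item[(iii)] each point of $\supp\xi$ lies in a closed interval of length $R^{-4}$ on which $U\le2$ almost everywhere.
\end{enumerate}
Let $\mathcal P\subset\R$ have at most $R$ points, and let $K\ge R$. Then, with probability at least $1-1/K$, the measure $\sigma:=\sum_i\delta_{x_i}-\xi$ satisfies
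\begin{equation}\label{eq:rig1}
|\sigma((-\infty,x])|\le C\log^2(K\jb x)\qquad\text{for all }x,
\end{equation}
and for all $i$,
\begin{equation}\label{eq:rig2}
x_i\ge-K,\qquad\dist\big(x_i,\mathcal P\cup\{x_j:j\ne i\}\big)\ge(K\jb{x_i})^{-C}.
\end{equation}
\end{proposition}

\begin{proof}
For $w\in\mathbb C$, define
\[
\varphi(w):=\int\log|w-y|\,d\sigma(y),\qquad \varphi_i(w):=\varphi(w)-\log|w-x_i|,
\]
where $\varphi_i$ is extended to $x_i$ by continuity. Note that $\varphi\to0$ at infinity. Let $\Sigma:=\sum_i\jb{x_i}^{-2}$ and $\kappa:=K+\Sigma$. The bound $\kappa\le CK$ will only be obtained in Step 4. As a barrier we use $b(w):=\int_R^{R+1}\log|w-y|\,dy$, which satisfies $|b(w)-\log\jb w|\le C\log R$.

For real $y$, let $\mathcal D_y$ be the disc with centre $y$ and radius $(R\jb y)^{-4}$. Replace the potential of $\xi|_{[y-1,y+1]}$ in $\varphi$ by its value at $y$. By (i) and \eqref{eq:hol}, we obtain
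\begin{equation}\label{eq:g}
\big|\varphi-\log|g_y|\big|\le1\qquad\text{on }\mathcal D_y,
\end{equation}
where $g_y$ is holomorphic and its zeros are the particles in $\mathcal D_y$. Moreover, $\varphi_i(x_i)=\log|g_{x_i}'(x_i)|$.

\paragraph{Step 1: an upper bound.} Let $A:=1+6/\beta$. Let $M$ be the maximum of $\varphi-Ab$ on $\supp\xi$, attained at $y_0$. This function is subharmonic off $\supp\xi$ and tends to $-\infty$ at infinity. Hence
\begin{equation}\label{eq:up}
\varphi\le M+Ab\qquad\text{on }\mathbb C .
\end{equation}
By \eqref{eq:g} and \eqref{eq:up}, $|g_{y_0}|\le C|g_{y_0}(y_0)|$ on $\mathcal D_{y_0}$. Cauchy's estimate then gives $\varphi(y)\ge\varphi(y_0)-C$ for $|y-y_0|\le c(R\jb{y_0})^{-4}$. By (iii) and the choice of $A$,
\begin{equation}\label{eq:BM}
\int\jb y^{-2-\beta}e^{\beta\varphi(y)-\frac\beta2U(y)}dy\ge R^{-C}e^{\beta M}.
\end{equation}

\paragraph{Step 2: moving one particle.} Let $x^{i,y}$ be the configuration with $x_i$ replaced by $y$, and let
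\[
\omega(x):=\jb x^{-2}+\sum_{u\in\mathcal P}|x-u|^{-1/2}\one_{|x-u|\le1}.
\]
Exchanging the integration variables $x_i$ and $y$ gives
\[
\E\sum_i\omega(x_i)\int\frac{\jb y^{-2}}{\jb y^{-2}+\sum_{j\ne i}\jb{x_j}^{-2}}\,\frac{p(x^{i,y})}{p(x)}\,dy=\Big(\int\omega\Big)\,\E\sum_i\frac{\jb{x_i}^{-2}}\Sigma\le CR .
\]
By Markov's inequality, the sum on the left is at most $CRK$ with probability at least $1-1/K$. We work on this event from now on. We have
\[
\frac{p(x^{i,y})}{p(x)}=\exp\Big(\beta\varphi_i(y)-\beta\varphi_i(x_i)-\frac\beta2U(y)+\frac\beta2U(x_i)\Big),
\]
and $\varphi_i(y)\ge\varphi(y)-\log(\jb y\jb{x_i})$. The denominator above is at most $1+\Sigma$. So \eqref{eq:BM} gives, for every $i$,
\begin{equation}\label{eq:low}
\varphi_i(x_i)\ge M+\tfrac12U(x_i)+\beta^{-1}\log\omega(x_i)-C\log(\kappa\jb{x_i}).
\end{equation}

\paragraph{Step 3: a lower bound.} By \eqref{eq:g}, \eqref{eq:up} and the maximum principle, the holomorphic function $g_{x_i}(w)/(w-x_i)$ is bounded by $e^M(R\jb{x_i})^C$ on $\mathcal D_{x_i}$. Comparing with \eqref{eq:low} at $w=x_i$, we get
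\begin{equation}\label{eq:conf}
\tfrac12U(x_i)+\beta^{-1}\log\omega(x_i)\le C\log(\kappa\jb{x_i}).
\end{equation}
By \eqref{eq:low} and (ii), the same function has modulus at least $e^M(\kappa\jb{x_i})^{-C}$ at $x_i$. By Cauchy's estimate, it keeps half of this lower bound on a closed disc $\mathcal D_i'$ about $x_i$ of radius $(\kappa\jb{x_i})^{-C}$, with a larger $C$. So $\mathcal D_i'$ contains no other particle, and
\[
\varphi(w)\ge M+\log|w-x_i|-C\log(\kappa\jb w)\qquad\text{on }\mathcal D_i' .
\]
Hence there is a constant $A'$, depending only on $\beta$, such that $\varphi+A'b\ge M-C\log\kappa$ on every circle $\partial\mathcal D_i'$.

For large $R$ we have $A'\le\rho$ on $[R,R+1]$. Thus $\varphi+A'b$ is superharmonic outside the discs $\mathcal D_i'$. It tends to $+\infty$ at infinity, so the same lower bound holds throughout this region. Together with \eqref{eq:up}, we obtain
\begin{equation}\label{eq:phi}
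|\varphi(w)-M|\le C\log(\kappa\jb w)+\log_+(1/\im w),\qquad w\in\mathbb H .
\end{equation}

\paragraph{Step 4: the discrepancy.} The gradient estimate for harmonic functions turns \eqref{eq:phi} into
\begin{equation}\label{eq:st}
\Big|\int\frac{d\sigma(y)}{y-w}\Big|\le\frac C{\im w}\Big(\log(\kappa\jb w)+\log_+\frac1{\im w}\Big).
\end{equation}
The imaginary part at $w=i$ gives $\Sigma\le CR+C\log(K+\Sigma)$, and so $\kappa\le CK$. Now \eqref{eq:rig2} follows from \eqref{eq:conf}, (ii), and the fact that $\mathcal D_i'$ contains only one particle.

Let $Z\ge K$ and $\epsilon:=Z^{-12}$. For an interval $F\subset[-2Z,2Z]$, let
\[
\psi_F(y):=\frac1\pi\int_F\im\frac1{y-u-i\epsilon}\,du\in[0,1].
\]
To estimate $\sigma(\psi_F)$, deform the segment $F+i\epsilon$ to the other three sides of a rectangle of height $Z$. Then \eqref{eq:st} gives $|\sigma(\psi_F)|\le C\log^2Z$. At distance at least $\sqrt\epsilon$ from the endpoints of $F$, we have $|\psi_F-\one_F|\le C\sqrt\epsilon Z^2\jb y^{-2}$.

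For $F\subset[-Z,Z]$, let $F^+$ and $F^-$ be $F$ enlarged and shrunk by $\sqrt\epsilon$ at both ends. Since $\Sigma\le CZ$, the number of particles in $F$ lies between $\sum_i\psi_{F^-}(x_i)-1$ and $\sum_i\psi_{F^+}(x_i)+1$. By (i) and H\"older's inequality, $|\xi(\psi_{F^\pm})-\xi(F)|\le1$. Hence $|\sigma(F)|\le C\log^2Z$. As $\sigma$ does not charge $(-\infty,-K)$, this proves \eqref{eq:rig1}.
\end{proof}

\section{Comparison of partition functions}\label{S5}

We return to the setting of Section \ref{S3}. For $\iota\in\{0,1\}$, \emph{system $\iota$} is the gas on $\{x_1<\dots<x_n\}$ with weight $e^{-\frac\beta2\mathcal H_\iota}$, where
\[
\mathcal H_\iota(x):=-\sum_{i\ne j}\log|x_i-x_j|+\sum_i\big(Q_n+\iota(f-\ell)\big)(x_i).
\]
Let $Z_\iota$ be its partition function. System $0$ is \eqref{eq:GbE}. In system $1$, the constraints have been replaced by their Lagrange multipliers $\ell$. Let $\mathcal A$ be the event that $(-\infty,a_j]$ contains exactly $m_j$ particles for each $j\in\mathcal J$. Let $Z_1^{\mathcal A}$ be the part of $Z_1$ that comes from $\mathcal A$.

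\begin{proposition}\label{P:comp}
For all sufficiently large $n$, both $\log(Z_1/Z_0)$ and $\log(Z_1^{\mathcal A}/Z_0)$ are within $C\Theta\log^5L$ of
\[
-\frac\beta2\big(I(\mu_*)+\mu_*(f-\ell)\big)-\Big(1-\frac\beta2\Big)S(\mu_*).
\]
\end{proposition}

\subsection{Splitting of the energy}

Let $\varpi_n$ be the signed measure that equals $\nu_0-\mathrm{sc}_n$ on $[0,3X]$, has constant density on $(3X,4X]$, vanishes elsewhere, and has mass zero. As $n\to\infty$, its density tends to zero uniformly. Hence $V_{\varpi_n}'\to0$ in $L^2$, and $V_{\varpi_n}'(x)=o(1)x^{-2}$ for $|x|\ge8X$. It follows that $\|V_{\varpi_n}\|_*\to0$.

For large $n$, the measures $\xi_\iota:=\mathrm{sc}_n+\varpi_n+(\nu_\iota-\nu_0)$ are positive and have mass $n$. We have $\xi_\iota=\nu_\iota$ on $(-\infty,3X]$, and $\xi_0=\xi_1$ outside $\Lambda$. Put $U_0:=\zeta$. Up to an additive constant, $Q_n+\iota(f-\ell)+V_{\xi_\iota}$ equals $\hat U_\iota+e_\iota$, where
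\[
\hat U_\iota:=U_\iota+(\zeta_n-\zeta)\one_{\R\setminus\Lambda},\qquad e_\iota:=(\zeta_n-\zeta)\one_\Lambda+V_{\varpi_n}+\iota e_X .
\]
For large $n$ we have $\|e_\iota\|_*\le1$. The function $\hat U_\iota$ is non-negative and vanishes $\xi_\iota$-almost everywhere. It equals $\zeta_n$ on $(3X,\infty)$ for both values of $\iota$. With $\sigma:=\sum_i\delta_{x_i}-\xi_\iota$, expanding the interaction and using Lemma \ref{L:W} gives
\begin{equation}\label{eq:split}
\mathcal H_\iota(x)=E_\iota+W_\R(\sigma)+\sum_i\hat U_\iota(x_i)+\sigma(e_\iota),
\end{equation}
where $E_\iota:=\xi_\iota(\frac12V_{\xi_\iota}+Q_n+\iota(f-\ell))$. The same expansion and \eqref{eq:cut} show that, for large $n$,
\begin{equation}\label{eq:E}
\begin{split}
E_1-E_0&=\cE(\chi h)+(\nu_1-\nu_0)(\zeta_n+V_{\varpi_n})+\mu_*(f-\ell)\\
&=I(\mu_*)+\mu_*(f-\ell)+O(1).
\end{split}
\end{equation}

Proposition \ref{P:rig} applies to both systems, with $\xi=\xi_\iota$ and $U=\hat U_\iota+e_\iota$. Indeed, (i) and (ii) follow from Proposition \ref{P:eq}. For (iii), note that $\hat U_\iota=0$ on $[R,4n^{2/3}]$. A point of the support in $[-R,R]$ is a limit of points of the support within a single component of $\R\setminus\{a_1,\dots,a_r\}$. This component has length at least $1/L$, and on it $U_\iota$ changes by at most $1$ within distance $R^{-4}$ of the point.

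\subsection{Localization of the energy}

Let $C_1$ be the constant in Proposition \ref{P:rig}, which we may take to be at least $1$. Set $D:=C_1\log^2(R\jb{3X})$, so that $D\le C\log^2L$. The \emph{mass coordinate} $t_\iota(x):=\nu_\iota((-\infty,x])$ maps $\Lambda$ onto $[0,t_*]$, where $t_*:=h_0(3X)$ for both systems. Let
\[
\mathcal N:=\big([0,t_*]\setminus(t_0(\mathcal R_0)\cap t_1(\mathcal R_1))\big)\cup\{m_j:j\in\mathcal J\}.
\]
By Proposition \ref{P:reg}, this is a union of at most $C\Theta$ closed intervals or points, of total length at most $2$. It contains $0$ and $t_*$.

The components of the closed $2D$-neighbourhood of $\mathcal N$ in $[0,t_*]$ are the \emph{bad blocks}. Each has length at least $2D$, and their total length is at most $C\Theta D$. The complementary intervals are the \emph{good blocks}. We use the same names for their preimages under $t_\iota$, which partition $\Lambda$ into at most $C\Theta$ intervals. Each good block then lies in one regular interval. Let $\mathcal P_\iota\subset\Lambda$ be the set of endpoints of these preimages.

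A configuration is \emph{$C_2$-rigid} for system $\iota$ if the following hold:
\begin{itemize}
\item $d(x):=\sigma((-\infty,x])$ satisfies $|d(x)|\le C_2\log^2(L\jb x)$ for all $x$;
\item no particle lies to the left of $\Lambda$;
\item each particle in $[-4X,4X]$ is at distance at least $L^{-C_2}$ from $\mathcal P_\iota$ and from the other particles.
\end{itemize}
Such a configuration has at most $C\Theta D$ particles in the bad blocks. In the next two lemmas, the constants may depend on $C_2$. We repeatedly use the fact that for every $u$,
\begin{equation}\label{eq:strad}
\iint_{x<u<y}F(y-x)\,dx\,dy=\int_0^\infty tF(t)\,dt .
\end{equation}

\begin{lemma}\label{L:loc}
For a $C_2$-rigid configuration,
\[
\Big|W_\R(\sigma)-W_{\R\setminus\Lambda}(\sigma)-\sum_{A\text{ good}}W_A(\sigma)\Big|\le C\Theta\log^5L .
\]
\end{lemma}

\begin{proof}
We must estimate the contribution of the pairs $x<y$ that are neither in the same good block nor both outside $\Lambda$. If one point is outside $[-4X,4X]$, the other is in $\Lambda$. Such pairs contribute at most $CX\int_{4X}^\infty y^{-2}\log^4(Ly)\,dy\le C\log^4L$.

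For the remaining pairs, $|d(y)-d(x)|\le CD$. Fix a sufficiently small $\epsilon_0=L^{-C}$, and first suppose that $y-x>\epsilon_0$. By \eqref{eq:strad}, the pairs separated by a given point of $\mathcal P_\iota$ contribute at most $CD^2\log L$. For pairs in one bad block $A$, use $(d(y)-d(x))^2\le CD|\sigma|((x,y])$. By \eqref{eq:strad}, they contribute at most $CD|\sigma|(A)\log L$. The total is at most $C\Theta D^2\log L$.

Now suppose that $\epsilon<y-x\le\epsilon_0$. Then $(x,y]$ contains at most one particle, necessarily in a bad block. All such short pairs around a particle in a bad block are among those we count. Also $\xi_\iota((x,y])\le L^C(y-x)^{1/3}$. Expand the square. By \eqref{eq:strad}, the terms involving $\xi_\iota$ contribute at most $L^C\epsilon_0^{1/3}\le1$, and each particle in a bad block contributes $\log(\epsilon_0/\epsilon)$. After subtraction of $1-\log\epsilon$, this is $O(\log L)$ per particle.
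\end{proof}

Let $\iota':=1-\iota$. A good block $A$ of system $\iota$ is mapped to the corresponding block $A'$ of system $\iota'$ by $T:=t_{\iota'}^{-1}\circ t_\iota$. This map sends $\nu_\iota|_A$ to $\nu_{\iota'}|_{A'}$, and $T'=\rho_\iota/(\rho_{\iota'}\circ T)$. By regularity, $|\log T'|\le C\log L$, and the variation measure $\mathsf v$ of $\log T'$ satisfies $\mathsf v(A)\le2$ and $\mathsf v([x,y])\le L^C(y-x)$.

\begin{lemma}\label{L:tr}
Let $x$ be $C_2$-rigid for system $\iota$. Let $x'$ be a configuration whose particles in $A'$ are the images under $T$ of the particles of $x$ in $A$, and let $\sigma':=\sum_i\delta_{x_i'}-\xi_{\iota'}$. Then
\[
\Big|W_{A'}(\sigma')-W_A(\sigma)-\sum_{x_i\in A}\log T'(x_i)\Big|\le C\log^5L .
\]
\end{lemma}

\begin{proof}
We have $\sigma'((Tx,Ty])=d(y)-d(x)$ for $x<y$ in $A$. Change variables by $T$ in the definition of $W_{A'}$. The cutoff becomes $Ty-Tx>\epsilon$. Near $x_i$ this reads $y-x>(1+o(1))\epsilon/T'(x_i)$, which adds $\log T'(x_i)$ in the limit by \eqref{eq:strad}. So the quantity to be bounded is
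\[
\iint_{x<y\text{ in }A}\Big(\frac{d(y)-d(x)}{y-x}\Big)^2\Big(\frac{T'(x)T'(y)(y-x)^2}{(Ty-Tx)^2}-1\Big)\,dx\,dy .
\]
By the mean value theorem, the second factor is at most $C\mathsf v([x,y])$ in modulus. By \eqref{eq:strad}, the pairs with $y-x>\epsilon_0$ contribute at most $CD^2\log L$, for any $\epsilon_0=L^{-C}$. For the other pairs, we use $(d(y)-d(x))^2\le CD|\sigma|((x,y])$ and $\mathsf v([x,y])\le L^C(y-x)$. They contribute at most $L^C\epsilon_0$, which is at most $1$ for a suitable $\epsilon_0$.
\end{proof}

\subsection{Proof of Proposition \ref{P:comp}}

Fix $\iota$. Let $\Omega$ be the set of configurations that satisfy \eqref{eq:rig1} and \eqref{eq:rig2} for system $\iota$, with $K=R$ and $\mathcal P=\mathcal P_\iota$. This set carries at least half of $Z_\iota$. Its elements are $C$-rigid and have $|d|\le D$ on $\Lambda$. To each $x\in\Omega$ we associate a set of \emph{targets} $x'$ in system $\iota'$.

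If $x_i>3X$, then $x_i':=x_i$. If $x_i$ is in a good block, then $x_i':=T(x_i)$. Now consider a bad block with mass coordinates $[t,t']$. Its particles have labels $i_0<i\le i_1$, where $|i_0-t|\le D$ and $|i_1-t'|\le D$, and $i_0=0$ if $t=0$. Let $\Pi$ be the continuous increasing function that is the identity on $[t+D,t'-D]$, or on $[0,t'-D]$ if $t=0$, and has slope $1/2$ elsewhere. The numbers $u_i:=\Pi(i-\frac12)$ lie in $[t+\frac14,t'-\frac14]$. They are at least $\frac12$ apart, and $|u_i-i|\le D+1$. We let $x_i'$ be any point of
\[
\Gamma_i:=\{y\in\Lambda:\ |t_{\iota'}(y)-u_i|\le\tfrac1{10},\ U_{\iota'}(y)=0\}.
\]
Since $\nu_{\iota'}(\Gamma_i)=1/5$ and $\|\rho_{\iota'}\|_{L^{3/2}(\Lambda)}\le L^C$, the set $\Gamma_i$ has Lebesgue measure at least $L^{-C}$.

Every target is ordered and has the same number of particles in each block as $x$. Its discrepancy is at most $D+2$ on $\Lambda$ and equals $d$ outside $\Lambda$. A fixed separation in the mass coordinate implies a separation $L^{-C}$ in space, and $T'\ge L^{-C}$. So every target is $C$-rigid.

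When $\iota'=1$, every target belongs to $\mathcal A$. Indeed, for $j\in\mathcal J$ the integer $m_j=t_1(a_j)$ lies in a bad block $[t,t']$ with $m_j\le t'-2D$, and either $m_j\ge t+2D$ or $t=0$. Thus $i_0\le m_j\le i_1$, and $\Pi$ is the identity on $[m_j-1,m_j+1]\cap[0,\infty)$. It follows that $x_i'\le a_j$ exactly when $i\le m_j$.

We now compare weights. Let $\mathcal T:=\sum\log T'(x_i)$, the sum being over the particles in good blocks. The particles outside $\Lambda$ are unchanged, and $W_{\R\setminus\Lambda}(\sigma')=W_{\R\setminus\Lambda}(\sigma)$. For the particles in $\Lambda$, outside a null set of configurations, we have $\hat U_{\iota'}(x_i')=0\le\hat U_\iota(x_i)$. Integration by parts bounds the last term of \eqref{eq:split} by $C$ for both configurations. So Lemmas \ref{L:loc} and \ref{L:tr} give
\begin{equation}\label{eq:HH}
\mathcal H_{\iota'}(x')-E_{\iota'}\le\mathcal H_\iota(x)-E_\iota+\mathcal T+C\Theta\log^5L .
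\end{equation}

On a good block $A$, integration by parts gives $|\int_A\log T'\,d\sigma|\le CD\log L$, while
\[
\int_A\log T'\,d\nu_\iota=\int_A\rho_\iota\log\rho_\iota-\int_{A'}\rho_{\iota'}\log\rho_{\iota'}.
\]
For any fixed $C'$ we have $\rho|\log\rho|\le C\rho\log L+L^{-C'}(1+\rho^{3/2})$. Hence the integral of $\rho_0|\log\rho_0|$ or $\rho_1|\log\rho_1|$ over the bad blocks is at most $C\Theta D\log L$. As $\rho_0=\rho_1$ outside $\Lambda$, we conclude that
\begin{equation}\label{eq:T}
\mathcal T=S(\nu_\iota)-S(\nu_{\iota'})+O(\Theta\log^3L).
\end{equation}

Split $\Omega$ according to the numbers of particles in the blocks. Different parts have disjoint sets of targets. Within one part, the labels in the bad blocks and the sets $\Gamma_i$ are fixed. The other coordinates are mapped injectively, with Jacobian $e^{\mathcal T}$. Inequality \eqref{eq:HH} holds for all admissible values of the bad coordinates of $x$ and of $x'$. There are at most $C\Theta D$ such coordinates. Each ranges over a set of measure at most $6X$ for $x$, and at least $L^{-C}$ for $x'$. Integrating \eqref{eq:HH} and using \eqref{eq:T}, we find that the targets have total weight at least
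\[
\frac{Z_\iota}2\exp\Big(-\frac\beta2(E_{\iota'}-E_\iota)-\Big(1-\frac\beta2\Big)\big(S(\nu_{\iota'})-S(\nu_\iota)\big)-C\Theta\log^5L\Big).
\]
For $\iota=0$ this is a lower bound for $Z_1^{\mathcal A}$, and for $\iota=1$ it is a lower bound for $Z_0$. Since $Z_1^{\mathcal A}\le Z_1$ and $S(\nu_0)=0$, the proposition follows from \eqref{eq:cut} and \eqref{eq:E}. \qed

\section{Proofs of the main results}\label{S6}

\subsection{Proof of Theorems \ref{Main1} and \ref{Main4}}

\begin{proof}[Proof of Theorem \ref{Main1}]
Let $F:=e^{-\frac\beta2\sum_if(x_i)}\one_{\mathcal A}$, and let $\E_n$ denote expectation under \eqref{eq:GbE}. On $\mathcal A$ we have $\sum_i\ell(x_i)=\mu_*(\ell)$ almost surely. Therefore
\[
\E_nF=e^{-\frac\beta2\mu_*(\ell)}Z_1^{\mathcal A}/Z_0 .
\]
By Proposition \ref{P:comp}, the asserted estimate holds for $\log\E_nF$ for all large $n$, with error $C\Theta\log^5L$. It remains to let $n\to\infty$.

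Apply \eqref{eq:rig2} to system $0$ with $\mathcal P=\{a_1,\dots,a_r\}$. For all large $n$ and all $K\ge R$, the probability that a particle lies within $K^{-C}$ of $\mathcal P$ is at most $1/K$. By Proposition \ref{P:RRV}, almost surely no $\lambda_i$ lies in $\mathcal P$. As $\lambda_i\to\infty$, the function $F$ is almost surely continuous at $(\lambda_i)$ for coordinatewise convergence of ordered sequences. The estimate for the problem with $2f$ in place of $f$ shows that $\limsup_n\E_nF^2<\infty$. So $F$ is uniformly integrable, and $\E_nF$ converges to the expectation in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main4}]
The law \eqref{eq:GbE} reweighted by $F$ is system $1$ conditioned on $\mathcal A$. By the preceding proof, it converges to the reweighted law of $(\lambda_i)$. Proposition \ref{P:comp} gives $Z_1^{\mathcal A}/Z_1\ge e^{-C\Theta\log^5L}$. Apply Proposition \ref{P:rig} to system $1$ with $K=Re^{C\Theta\log^5L}$. Then \eqref{eq:rig1} holds with conditional probability at least $1-1/L$. As $n\to\infty$, the distribution function of $\xi_1$ converges locally uniformly to that of $\nu_1$, which is within $1$ of that of $\mu_*$. On each half-line $(-\infty,Z]$, the asserted inequality defines a closed set of configurations. We let $n\to\infty$ and then $Z\to\infty$.
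\end{proof}

\subsection{Proof of Theorem \ref{Main2}}

If $f_k(x):=kf(k^{-2/3}x)$, then $\sum_if_k(\lambda_i)=k^2\mu_k(f)$, and $\mu^{f_k}$ is the dilation of $\mu^f$ described in Remark \ref{R:scale}. In this subsection, constants may also depend on $f$.

\begin{proof}[Proof of part (a)]
Let $\mathcal F$ be the vector space of continuous, piecewise linear functions with finitely many pieces that are constant near $-\infty$ and zero near $+\infty$. The maps $\mu\mapsto\mu(f)$, $f\in\mathcal F$, generate the topology of $\mathcal M$. By Theorem \ref{Main1},
\[
\lim_{k\to\infty}k^{-2}\log\E\,e^{-\frac\beta2k^2\mu_k(f)}=-\frac\beta2J(f),\qquad f\in\mathcal F .
\]
For $f,g\in\mathcal F$, the quotient $(J(f+tg)-J(f))/t$ lies between $\mu^{f+tg}(g)$ and $\mu^f(g)$. Since $\mu^{f+tg}\to\mu^f$ as $t\to0$, the concave function $J$ is Gateaux differentiable.

We use the projective form of the G\"artner--Ellis theorem \cite[Corollary 4.6.11]{DZ}. It states that a limiting logarithmic moment generating function that is finite and Gateaux differentiable on a vector space yields the LDP in the algebraic dual with its weak topology, the good rate function being the Legendre transform. Extend $I$ by $+\infty$ to the dual of $\mathcal F$. By Lemma \ref{L:I}, it is convex and lower semicontinuous. So the Legendre transform is $\frac\beta2I$ by convex duality. As $\mu_k\in\mathcal M$ and $I=\infty$ outside $\mathcal M$, the LDP holds in $\mathcal M$.
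\end{proof}

\begin{proof}[Proof of part (b)]
Let $f'$ be supported in $[-Y_0,Y_0]$, and let $l:=\lceil k^{2/(2+\alpha)}\rceil$. Replace $f$ on this interval by its cubic Hermite interpolant on $l$ equal subintervals. The resulting function $\bar f$ satisfies $\|\bar f'\|_{C^{\alpha}}\le C$ and $|f-\bar f|\le\eta:=Cl^{-1-\alpha}$. Fix a piecewise cubic $C^1$ function $g\ge0$ that is $1$ on $(-\infty,Y_0]$ and $0$ on $[Y_0+1,\infty)$. Put $f^\pm:=\bar f\pm\eta g$.

Then $f^-\le f\le f^+$ and $|J(f^\pm)-J(f)|\le C\eta$. The dilations of $f^\pm$ define deviation problems of size $k^C$ with $l+2$ levels. Since $l\log^8k+k^2\eta=o(k)$, Theorem \ref{Main1} reduces the claim to the convergence $S(\mu^{f^\pm})\to S(\mu^f)$.

Write $\rho^\pm$ for the density of $\mu^{f^\pm}$. There are no constraints and $f^\pm$ is $C^1$, so every $\psi$ is admissible in the proof of \eqref{eq:quad}. Hence we may take all $p_j=0$. The values $I(\mu^{f^\pm})$ are bounded uniformly in $k$, and so are the masses of $[-Y,Y]$ and the functions $s_1$ on $[-Y+1,Y-1]$; here $Y=Y_0+3$. By \eqref{eq:quad}, outside a fixed compact set we have $\rho^\pm=0$ on the left and $|\rho^\pm-\rho_0|\le Cx^{-3/2}$ on the right.

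On that compact set, which we take to contain $[-Y,Y]$, the density $\rho^\pm$ is bounded for each $k$ by \eqref{eq:q}, because $(f^\pm)'$ is Lipschitz. The same formula gives
\[
\rho^\pm(x)^2\le C+C\int_{-Y}^Y|y-x|^{\alpha-1}\rho^\pm(y)\,dy ,
\]
so the bound is uniform in $k$. We know that $\mu^{f^\pm}\to\mu^f$, and that $(f^\pm)'\to f'$ uniformly. For each $x$, the kernel in \eqref{eq:q} therefore converges in $L^1(dy)$, and the densities converge weakly-$*$ in $L^\infty_{\mathrm{loc}}$. The functions $s_1$ converge by the uniform tail bound. Thus every term of \eqref{eq:q} converges, and $\rho^\pm$ converges pointwise. Its limit is necessarily the density of $\mu^f$. Dominated convergence now shows that $S(\mu^f)$ is defined and equals $\lim S(\mu^{f^\pm})$.
\end{proof}

\subsection{Proof of Theorem \ref{Main3}}

Let $y:=\Delta/k\to0$, and let $\mu$ minimize $I$ subject to $h_\mu(1)=y$. By Remark \ref{R:scale},
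\begin{equation}\label{eq:md}
\log\PP(N(\lambda)=m)=-\frac\beta2k^2I(\mu)-\Big(1-\frac\beta2\Big)kS(\mu)+O(\log^6k).
\end{equation}
Equation \eqref{eq:quad} reads $s(w)^2=-w-p/(1-w)$, with $p\ne0$. Taking $y$ times a fixed tent function as a competitor for $h_\mu$ shows that $I(\mu)=O(y^2)$. By \eqref{eq:Gsq} at $w=i$, it follows that $p\to0$.

Write $G:=s-i\sqrt w$. Outside the two discs of radius $10|p|$ about $0$ and $1$,
\[
G(w)=\frac{ip}{2\sqrt w\,(1-w)}\Big(1+O\Big(\frac{|p|}{|w||1-w|}\Big)\Big).
\]
Inside them, $|G(w)|\le C(1+|p/(1-w)|^{1/2})$. Since $\mu-\nu_0$ has mass zero and density $\pi^{-1}\im G$, this and \eqref{eq:pars} give
\begin{align*}
y&=-\frac1\pi\int_1^\infty\im G(x)\,dx=\frac p{2\pi}\log\frac1{|p|}+O(|p|),\\
\cE(h_\mu)&=\frac1\pi\int_{\mathbb H}|G|^2=\frac{p^2}4\log\frac1{|p|}+O(p^2).
\end{align*}
The measure $\mu$ does not charge $(-\infty,-10|p|)$, so $\mu(\zeta)=O(|p|^{5/2})$. Therefore
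\[
I(\mu)=(1+o(1))\frac{\pi^2y^2}{\log(1/|y|)}.
\]
On the positive axis outside the two discs, the integrand of $S(\mu)$ is at most $C|G(x)|(1+|\log x|)$ in modulus. The discs contribute $O(|p|)$. Hence $S(\mu)=O(|y|)$. The last two terms of \eqref{eq:md} are thus $O(|\Delta|+\log^6k)$. This is $o(\Delta^2/\log k)$ when $|\Delta|\ge\log^4k$, and the theorem follows. \qed

\end{document}
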